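\documentclass[a4paper,11pt]{amsart}

\usepackage{amsthm,amsfonts,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}{Problem}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{claim}{Claim}[theorem]

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Sp}{\mathbb{S}}

\begin{document}

\title[On the real equimultiplicity problem]
{On the real equimultiplicity problem for bi-Lipschitz trivial families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Zariski's multiplicity question, Real analytic set, Bi-Lipschitz triviality, Multiplicity mod 2, Free involution}
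\subjclass[2020]{14B05, 14P25, 32S15, 57S17}

\begin{abstract}
We determine the dimensions in which the multiplicity mod $2$ is constant in every bi-Lipschitz trivial family of real analytic germs: this happens exactly when the germs have dimension at most two. In those dimensions, and in any codimension, the multiplicity mod $2$ is preserved by all bi-Lipschitz homeomorphisms. For each $d\geq 3$, we construct an algebraic family of irreducible $d$-dimensional isolated singularities which is trivialized by a semialgebraic bi-Lipschitz homeomorphism of the ambient space, and in which the parity of the multiplicity changes. This follows from a realization theorem: any two free involutions of a closed manifold occur as the antipodal mappings on the links of the special and of the general tangent cone of such a family.
\end{abstract}

\maketitle

\section{Introduction}

In 1971, Zariski \cite{Zariski} asked whether the embedded topological type of a complex hypersurface germ determines its multiplicity. The version of this question for families is one of the basic problems of equisingularity theory:

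\begin{problem}[Equimultiplicity problem]\label{prob:complex}
Is the multiplicity constant in a topologically trivial family of complex hypersurface germs?
\end{problem}

Families can be much more rigid than pairs of germs. Fern\'andez de Bobadilla and Pe{\l}ka \cite{BobadillaP} gave a positive answer to Problem \ref{prob:complex} for isolated singularities, whereas two ambiently homeomorphic isolated singularities with different multiplicities were recently announced in \cite{OpenAI}. On the metric side, Comte \cite{Comte} showed that the multiplicity of complex analytic sets is preserved by bi-Lipschitz homeomorphisms whose constants are close enough to $1$. With arbitrary constants, it is preserved in dimension at most two \cite{BobadillaFS}, but not in higher dimensions \cite{BirbrairFSV}. See \cite{Sampaio26} for recent progress on hypersurfaces.

For real analytic sets only the parity of the multiplicity can be expected to be invariant, and topological triviality is too weak even for that: the curves $y^3=x^4+tx^2$ form a topologically trivial family in which the multiplicity drops from $3$ to $2$. The natural real counterpart of Problem \ref{prob:complex} is therefore a metric one:

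\begin{problem}[Real equimultiplicity problem]\label{prob:real}
Let $\{(X_t,0)\}$ be a bi-Lipschitz trivial family of real analytic germs of dimension $d$. Is $m(X_t,0) \bmod 2$ independent of $t$?
\end{problem}

The metric invariance of the multiplicity mod $2$ has been established under various restrictions. Risler \cite{Risler} proved it for curves. Fukui, Kurdyka and Paunescu \cite{FukuiKP} conjectured it for bi-Lipschitz homeomorphisms which are subanalytic and arc-analytic. Valette \cite{Valette} proved their conjecture for hypersurfaces, together with a real counterpart of Comte's theorem, and Fernandes, Jelonek and Sampaio \cite{FernandesJS} proved it in general. Sampaio treated surfaces in $\R^3$ \cite{Sampaio21}, as well as homeomorphisms which, like their inverses, are differentiable at the origin \cite{Sampaio22a}. As far as we know, Problem \ref{prob:real} has remained undecided, even for algebraic families of isolated singularities with a semialgebraic trivialization.

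Here we solve Problem \ref{prob:real} for every $d$. The answer is positive if $d\leq 2$; in fact, in these dimensions the multiplicity mod $2$ is a bi-Lipschitz invariant, whatever the codimension (see Theorem \ref{thm:surfaces}). The answer is negative for each $d\geq 3$, already for algebraic families of irreducible isolated singularities with an ambient semialgebraic trivialization (see Theorem \ref{thm:counterexample}). Our examples have large codimension, and we do not decide the problem for the subclass of hypersurfaces, nor its complex analogue.

Both answers use the description of the multiplicity mod $2$, developed in \cite{Valette,Sampaio22b,FernandesJS}, by means of a cycle in the tangent cone and the antipodal mapping on it. A bi-Lipschitz homeomorphism preserves the cycle but may change the involution. We show that all free involutions of a $1$-dimensional cycle give the same parity, and that this fails in every higher dimension (see Propositions \ref{prop:graphs} and \ref{prop:two_involutions}). The idea of producing bi-Lipschitz equivalent cones from two free actions on the same link comes from \cite{BirbrairFSV}, and was applied to real cones in \cite{FernandesJS2}. It gives pairs of germs. To obtain a family, we prove that any two free involutions of a closed manifold can be realized in a single bi-Lipschitz trivial algebraic family (see Theorem \ref{thm:realization}).

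\section{Preliminaries}

Subsets of $\R^n$ carry the distance induced by the Euclidean norm. We write $\PP^n$ for the real projective space and $a(x)=-x$ for the antipodal mapping. Homology and cohomology have coefficients in $\Z/2$.

\subsection{Bi-Lipschitz trivial families}

\begin{definition}
A {\bf family of real analytic germs} is a real analytic set $X$, defined near the origin of $\R^n\times\R$ and containing the axis $\{0\}\times\R$ there. Its members are the germs at $0$ of the sets $X_t=\{x;\,(x,t)\in X\}$. The family is {\bf bi-Lipschitz trivial} if there is a germ of bi-Lipschitz homeomorphism
$$
h\colon (X_0\times\R,0)\to (X,0),\qquad h(x,t)=(h_t(x),t),
$$
with $h_0={\rm id}$ and $h_t(0)=0$. The trivialization is {\bf ambient} if it extends to a bi-Lipschitz homeomorphism of $(\R^n\times \R,0)$ of the same form.
\end{definition}

\subsection{Multiplicity and the odd part of the tangent cone}

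Let $(X,0)\subset(\R^n,0)$ be a real analytic germ of dimension $d\geq1$. Its {\bf multiplicity} $m(X,0)$ is the multiplicity of its complexification. Its {\bf tangent cone} $C(X,0)$ is the set of limits of sequences $x_j/t_j$ with $x_j\in X$ and $t_j\to0^+$. We put $C_X=C(X,0)\cap\Sp^{n-1}$.

Outside a closed subanalytic cone of dimension less than $d$, each $v\in C(X,0)$ has the following property (see \cite{KurdykaR}). The tangent cone is a $d$-dimensional manifold near $v$, and there are an integer $k_X(v)$ and arbitrarily small neighbourhoods $U\subset \R^n$ of $v$ such that, for small $t>0$, the set $U\cap t^{-1}X$ has exactly $k_X(v)$ connected components. Each of them is a graph over a ball of $C(X,0)$ around $v$, and tends uniformly to this ball as $t\to 0^+$. We call such vectors {\bf simple}, and we call these components {\bf sheets}. The function $k_X$ is locally constant.

\begin{definition}
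The {\bf odd part} $C'_X\subset \Sp^{n-1}$ is the closure of the set of simple unit vectors $v$ for which $k_X(v)$ is odd.
\end{definition}

An {\bf Euler cycle} of dimension $e$ is a compact polyhedron, empty or of pure dimension $e$, in which each $(e-1)$-simplex is a face of an even number of $e$-simplices. It has a fundamental class mod $2$. The next result is due to Valette \cite{Valette} for hypersurfaces. For the general case, see \cite{Sampaio22b} and \cite[Section 2 and the proof of Theorem 4.2]{FernandesJS}.

\begin{proposition}\label{prop:odd_part}
The set $C'_X$ is an Euler cycle of dimension $d-1$, and $a(C'_X)=C'_X$. The number of points in which $C'_X/a\subset\PP^{n-1}$ meets a generic projective subspace of codimension $d-1$ is congruent to $m(X,0)$ mod $2$.
\end{proposition}

The metric invariance of the odd part is proved in \cite{Sampaio21}. We recall the argument, since we need it for homeomorphisms which may not be subanalytic.

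\begin{proposition}\label{prop:odd_invariance}
If two real analytic germs $(X,0)$ and $(Y,0)$ of dimension $d\geq1$ are bi-Lipschitz homeomorphic, then $C'_X\times\R$ and $C'_Y\times\R$ are homeomorphic.
\end{proposition}

\begin{proof}
Let $h\colon(X,0)\to(Y,0)$ be bi-Lipschitz, and extend $h$ and $h^{-1}$ to Lipschitz mappings of the ambient spaces. By the Arzel\`a--Ascoli theorem, there is a sequence $t_j\to0^+$ such that the mappings $h_j(x)=h(t_jx)/t_j$, and the corresponding rescalings of $h^{-1}$, converge uniformly on compact sets. The limits restrict to a bi-Lipschitz homeomorphism $\psi\colon C(X,0)\to C(Y,0)$ with $\psi(0)=0$ and to its inverse (see \cite{Sampaio16}).

Suppose that $v$ and $\psi(v)$ are both simple. Choose neighbourhoods $U'$ of $\psi(v)$ and $U$ of $v$ as above, with $U$ so small that $h_j(U\cap t_j^{-1}X)\subset U'$ for large $j$. Then $h_j$ sends each sheet in $U$ into a sheet in $U'$. For large $j$, every sheet in $U'$ contains a point so close to $\psi(v)$ that its preimage lies in $U$. Hence $k_X(v)\geq k_Y(\psi(v))$, and equality holds by symmetry.

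The preimage under $\psi$ of a closed set of dimension less than $d$ is nowhere dense in any $d$-dimensional manifold. So the vectors $v$ just considered are dense among the simple vectors, and the same is true of their images. It follows that $\psi$ maps the cone over $C'_X$ onto the cone over $C'_Y$. It remains to remove the vertices.
\end{proof}

\subsection{Algebraic approximation}

We use the following form of the Nash--Tognoli theorem, due to Akbulut and King and to Benedetti and Tognoli (see \cite[Sections 2.7 and 2.8]{AkbulutK} and \cite{BenedettiT}). Recall that every algebraic subset of a product of real projective spaces is biregularly isomorphic to a compact algebraic subset of some $\R^l$.

\begin{theorem}\label{thm:approximation}
Let $W$ be a compact nonsingular real algebraic set whose homology mod $2$ is generated by the classes of nonsingular algebraic subsets. Let $P$ be a closed smooth manifold and let $f\colon P\to W$ be a smooth mapping. Then there are a compact nonsingular real algebraic set $Z$, a diffeomorphism $\sigma\colon P\to Z$ and a regular mapping $g\colon Z\to W$ such that $g\circ\sigma$ is as close to $f$ as we wish in the $C^1$ topology.
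\end{theorem}

\section{Free involutions}

\begin{definition}
Let $L$ be an Euler cycle of dimension $e$, and let $\iota$ be an involution of $L$ without fixed points which is simplicial for some triangulation. Let $w\in H^1(L/\iota)$ be the class of the double covering $L\to L/\iota$. The {\bf degree} of $(L,\iota)$ is
$$
\deg(L,\iota)=\langle w^e,[L/\iota]\rangle\in\Z/2 .
$$
\end{definition}

This applies to smooth free involutions of closed manifolds, and to the antipodal mapping on $C'_X$. In the latter case $w$ is the restriction of the hyperplane class, so Proposition \ref{prop:odd_part} reads
\begin{equation}\label{eq:multiplicity}
m(X,0)\equiv\deg(C'_X,a) \pmod 2 .
\end{equation}

We first consider the case $e=1$. Our graphs are finite and may have loops and multiple edges. An automorphism of a graph is a permutation of its vertices and half-edges which respects incidence, so automorphisms form a finite group. An involution is free if it fixes no vertex and maps no edge to itself.

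\begin{proposition}\label{prop:graphs}
Let $G$ be a graph in which every vertex has even valence. Then any two free involutions $\iota,\iota'$ of $G$ have the same degree.
\end{proposition}

\begin{proof}
Let $A$ be a set of vertices containing exactly one element of each $\iota$-orbit. Let $\mathcal E(A)$ be the set of $\iota$-orbits of edges which have one end in $A$ and the other in $\iota(A)$. The characteristic function of $\mathcal E(A)$ is a cocycle on $G/\iota$ representing $w$. Therefore
\begin{equation}\label{eq:cut}
\deg(G,\iota)\equiv\#\mathcal E(A)\pmod 2 .
\end{equation}

For an involution $z$ of $G$, let $G^z$ be the subgraph formed by the fixed vertices and by the edges whose two half-edges are fixed. Its valences are even, because $z$ pairs off the remaining half-edges at each fixed vertex.

\begin{claim}\label{claim:localization}
If $z$ commutes with $\iota$ and $\iota z$ is free, then $\deg(G,\iota)=\deg(G^z,\iota)$.
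\end{claim}

\begin{proof}[Proof of Claim \ref{claim:localization}]
Neither $\iota$ nor $\iota z$ fixes a vertex, so $\iota$ acts freely on the set of $z$-orbits of vertices. Thus we can choose $A$ with $z(A)=A$, and then $z$ acts on $\mathcal E(A)$. Suppose that it fixes the orbit of an edge $\epsilon$. Since $\iota z$ is free, we cannot have $z(\epsilon)=\iota(\epsilon)$, so $z(\epsilon)=\epsilon$. Exactly one end of $\epsilon$ lies in $A$, hence $z$ fixes both half-edges of $\epsilon$. So the fixed points of $z$ in $\mathcal E(A)$ are precisely the elements of $\mathcal E(A)$ which lie in $G^z/\iota$. The other elements come in pairs, and the claim follows from (\ref{eq:cut}), applied to $G$ and to $G^z$.
\end{proof}

Conjugating an involution by an automorphism changes neither its freeness nor its degree. By Sylow's theorem, we may therefore assume that $\iota$ and $\iota'$ belong to the same $2$-subgroup of ${\rm Aut}(G)$. Then $\rho=\iota\iota'$ has order $2^r$, and we argue by induction on $r$. If $r=0$, then $\iota=\iota'$.

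Let $r\geq1$. The involution $z=\rho^{2^{r-1}}$ commutes with $\iota$ and $\iota'$. We have
$$
\iota\rho^{2j}=\rho^{-j}\iota\rho^j,\qquad \iota\rho^{2j+1}=\rho^{-j}\iota'\rho^j ,
$$
so all the involutions $\iota\rho^j$ are free. In particular, $\iota z$ and $\iota'z$ are free. By Claim \ref{claim:localization}, the degrees of $\iota$ and $\iota'$ can both be computed on $G^z$. There the order of $\iota\iota'$ divides $2^{r-1}$, and the induction hypothesis applies.
\end{proof}

In higher dimensions the situation is different, even for manifolds.

\begin{proposition}\label{prop:two_involutions}
For every $e\geq2$, there is a closed connected smooth manifold of dimension $e$ which has a smooth free involution of degree $0$ and a smooth free involution of degree $1$.
\end{proposition}

\begin{proof}
Let $\xi_0$ be the trivial vector bundle of rank $e$ over $\Sp^1$, and let $\xi_1$ be the non-orientable one. Denote their unit sphere bundles by $T$ and $K$. Thus $T=\Sp^1\times\Sp^{e-1}$, and $K$ is connected and non-orientable. They are double coverings of the projective bundles $\PP(\xi_0)$ and $\PP(\xi_1)$, and in each case the class $w$ of the covering is the tautological class. The relation $w^e=w_1(\xi_i)\,w^{e-1}$ in $H^*(\PP(\xi_i))$ gives
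$$
\langle w^e,[\PP(\xi_i)]\rangle=\langle w_1(\xi_i),[\Sp^1]\rangle=i,\qquad i=0,1 .
$$

Put $M_i=\PP(\xi_i)\,\#\,K$, and pull the covering back by the mapping $M_i\to\PP(\xi_i)$ which collapses the second summand. This mapping has degree $1$ mod $2$, so the deck involution of the resulting covering of $M_i$ has degree $i$. The two total spaces are
$$
T\,\#\,K\,\#\,K\qquad\text{and}\qquad K\,\#\,K\,\#\,K .
$$
Each of them is obtained from $K\,\#\,K$ by surgery on an embedding of $\Sp^0\times D^e$, where $D^e$ is the closed disc. Since $K\,\#\,K$ is connected, non-orientable and of dimension at least $2$, any two such embeddings are ambient isotopic, by the disc theorem. Hence the two total spaces are diffeomorphic.
\end{proof}

\section{Invariance of the multiplicity mod 2 in dimension at most two}

\begin{theorem}\label{thm:surfaces}
Let $(X,0)\subset(\R^n,0)$ and $(Y,0)\subset(\R^m,0)$ be real analytic germs of dimension $d\leq2$. If they are bi-Lipschitz homeomorphic, then $m(X,0)\equiv m(Y,0) \bmod 2$.
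\end{theorem}

\begin{proof}
There is nothing to prove if $d=0$. By (\ref{eq:multiplicity}) and Proposition \ref{prop:odd_invariance}, it suffices to recover $\deg(C'_X,a)$ from the topological space $C'_X\times\R$. If $d=1$, this degree is half the number of its connected components, reduced mod $2$.

Let $d=2$. The Euler cycle $C'_X$ is the disjoint union of some number $c$ of circles and of a graph $G$ whose valences are even and at least $4$. The antipodal mapping preserves both parts. An invariant circle contributes $1$ to the degree, and a pair of interchanged circles contributes $0$. Therefore
$$
\deg(C'_X,a)\equiv c+\deg(G,a)\pmod 2 .
$$
An involution of an open interval has a fixed point, so $a$ maps no edge of $G$ to itself. Hence it induces a free involution of the graph $G$. By Proposition \ref{prop:graphs}, $\deg(G,a)$ depends only on the isomorphism class of $G$.

Finally, the space $C'_X\times\R$ determines both $c$ and $G$. Indeed, $c$ is the number of its connected components which are topological surfaces, and the union of the other components is $G\times\R$. The vertices of $G$ correspond to the connected components of the set where $G\times\R$ is not a surface. The edges correspond to the connected components of the complement of this set, and the ends of an edge are read from the closure of the corresponding component.
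\end{proof}

\section{Solution of the real equimultiplicity problem}

\subsection{The realization theorem}

\begin{theorem}\label{thm:realization}
Let $L$ be a non-empty closed smooth manifold of dimension $d-1\geq1$, and let $\iota_0,\iota_1$ be smooth free involutions of $L$. Then there are a real algebraic cone $X\subset\R^N\times\R$ containing $\{0\}\times\R$ and a semialgebraic bi-Lipschitz homeomorphism $h(x,t)=(h_t(x),t)$ of $\R^N\times\R$ such that:
\begin{enumerate}
\item[(i)] $h_0={\rm id}$, $\|h_t(x)\|=\|x\|$ and $h_t(X_0)=X_t$, for all $x$ and $t$;
\item[(ii)] $X_t\setminus\{0\}$ is nonsingular of dimension $d$, and $C'_{X_t}=C_{X_t}$, for all $t$;
\item[(iii)] $(C_{X_0},a)$ is equivariantly diffeomorphic to $(L,\iota_0)$, and $(C_{X_t},a)$ is equivariantly diffeomorphic to $(L,\iota_1)$ for all $t\neq0$.
\end{enumerate}
\end{theorem}

\begin{proof}
For each $n\geq2$, let
$$
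W_n=\{([x:t],[v])\in\PP^n\times\PP^{n-1};\ x\in\R v\}
$$
be the blowing-up of $\PP^n$ at the point $o=[0:1]$. Identify $\PP^1$ with $\R\cup\{\infty\}$, and consider the double covering
$$
q\colon\Sp^{n-1}\times\PP^1\to W_n,\qquad q(v,r)=([rv:1],[v]),\quad q(v,\infty)=([v:0],[v]).
$$
Its deck transformation is $(v,r)\mapsto(-v,-r)$. The image of $\{r=0\}$ is the exceptional divisor $E$, and the image of $\{r=\infty\}$ is the hyperplane at infinity $H$. Both are copies of $\PP^{n-1}$.

For a closed smooth submanifold $P\subset W_n$ and $r\in\PP^1$, we put
$$
P_r=\{v\in\Sp^{n-1};\ q(v,r)\in P\}.
$$
We have $P_{-r}=-P_r$, so $P_0$ and $P_\infty$ are invariant under $a$. We call $P$ {\bf admissible} if the projection $q^{-1}(P)\to\PP^1$ is a submersion and there are equivariant diffeomorphisms
$$
(P_\infty,a)\cong(L,\iota_0),\qquad (P_0,a)\cong(L,\iota_1).
$$
Admissibility is preserved by perturbations of the embedding which are small in the $C^1$ topology. This is clear for the first condition. That condition implies that $P$ is transverse to $E$ and to $H$. Hence $P\cap E=P_0/a$ and $P\cap H=P_\infty/a$ only move by isotopies in $\PP^{n-1}$, and these lift to equivariant isotopies in $\Sp^{n-1}$.

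\begin{claim}\label{claim:smooth}
For some $n$, there is an admissible submanifold of $W_n$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim:smooth}]
For $k$ large, the classifying mapping $L/\iota_i\to\PP^{k-1}$ of the double covering can be chosen to be an embedding. It lifts to an embedding $e_i\colon L\to\Sp^{k-1}$ with $e_i\circ\iota_i=-e_i$. Take a smooth function $\theta\colon[0,\infty]\to[0,\pi/2]$ which equals $0$ on $[0,1]$ and $\pi/2$ on $[2,\infty]$, and let $n=2k$. For $r\in[0,\infty]$, let $P_r\subset\Sp^{n-1}$ be the image of the embedding
$$
p\mapsto\big(\cos\theta(r)\,e_1(p),\ \sin\theta(r)\,e_0(p)\big),
$$
and put $P_{-r}=-P_r$. Near $r=0$ and near $r=\infty$, the manifold $P_r$ is independent of $r$ and invariant under $a$. So $\bigcup_r P_r\times\{r\}$ is a closed smooth submanifold of $\Sp^{n-1}\times\PP^1$. It is invariant under the deck transformation, and its projection to $\PP^1$ is a submersion. Its image under $q$ is admissible.
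\end{proof}

\begin{claim}\label{claim:algebraic}
For some $N$, there is an admissible submanifold of $W_N$ which is a nonsingular real algebraic subset.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim:algebraic}]
The variety $W_n$ is a $\PP^1$-bundle over $\PP^{n-1}$, and $E$ is a section. Its homology is thus generated by the parts of $W_n$ and of $E$ which lie over linear subspaces of $\PP^{n-1}$. We apply Theorem \ref{thm:approximation} to the inclusion of the submanifold given by Claim \ref{claim:smooth}. We get a compact nonsingular algebraic set $Z$ and a regular mapping $g\colon Z\to W_n$ which is a smooth embedding with admissible image. The set $g(Z)$ may fail to be Zariski closed, so we shall use the graph of $g$ instead.

By means of a stereographic projection, we may assume that $Z$ is an algebraic subset of a unit sphere $\Sp^{l-1}$. Write the points of $\R^N=\R^n\times\R^{l\times n}$ as pairs $(v,B)$, where $B$ is an $l\times n$ matrix. For $u\in\Sp^{l-1}$, the linear mapping
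$$
A_u\colon\R^n\to\R^N,\qquad A_u(v)=\tfrac1{\sqrt2}\,(v,\,uv^{T}),
$$
preserves the norm. Define a regular mapping
$$
J\colon W_n\times\Sp^{l-1}\to W_N,\qquad J\big(([x:t],[v]),u\big)=([A_u(x):t],[A_u(v)]).
$$
Its image is the algebraic set of the points $([(y,B'):t],[(v,B)])\in W_N$ such that
$$
\|B\|^2=\|v\|^2,\qquad \|v\|^2B=Bvv^{T}.
$$
Indeed, the first equation forces $v\neq0$, and then the two equations say that $B=uv^T$ for the unit vector $u=Bv/\|v\|^2$. Moreover, $(y,B')$ is a multiple of $(v,B)$, so $(y,t)\neq0$. Thus $J$ has a regular inverse on this set, which sends the point above to $\big(([\sqrt2\,y:t],[v]),u\big)$.

Consequently, $P=\{J(g(u),u);\ u\in Z\}$ is a nonsingular algebraic subset of $W_N$. On the double coverings, $J$ is given by $((v,r),u)\mapsto(A_u(v),r)$. It therefore induces a diffeomorphism $q^{-1}(g(Z))\to q^{-1}(P)$ which preserves $r$ and commutes with the deck transformations. Hence $P$ is admissible.
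\end{proof}

Fix $P\subset W_N$ as in Claim \ref{claim:algebraic}, and let $Y\subset\PP^N$ be its image. The blowing-up is a biregular isomorphism over $\PP^N\setminus\{o\}$, and $o\in Y$. So $Y$ is a real algebraic set, and $Y\setminus\{o\}$ is nonsingular of dimension $d$ and transverse to the hyperplane $t=0$. We define $X\subset\R^N\times\R$ to be the affine cone over $Y$. Then each $X_t\setminus\{0\}$ is nonsingular of dimension $d$, and
\begin{equation}\label{eq:fibres}
X_t=\{0\}\cup\big\{x\neq0;\ x/\|x\|\in P_{\|x\|/t}\big\},
\end{equation}
where $\|x\|/0=\infty$.

By (\ref{eq:fibres}), $X_0$ is the cone over $P_\infty$. If $t\neq0$, the section of $X_t$ by the sphere of radius $\varrho$, rescaled to the unit sphere, is $P_{\varrho/t}$. By Ehresmann's theorem, this is the image of an embedding of $P_0$ which tends to the inclusion in the $C^1$ topology as $\varrho\to0^+$. Therefore $C_{X_t}=P_0$, and there is exactly one sheet at each simple vector. This proves (ii) and (iii).

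To construct $h$, we put $L_s=P_{s/(1-s)}$ for $s\in[0,1]$. Thus $L_1=P_\infty$.

\begin{claim}\label{claim:isotopy}
There are homeomorphisms $\psi_s$ of $\Sp^{N-1}$, for $s\in[0,1]$, with $\psi_1={\rm id}$ and $\psi_s(L_1)=L_s$, such that $(v,s)\mapsto\psi_s(v)$ and $(v,s)\mapsto\psi_s^{-1}(v)$ are semialgebraic and Lipschitz.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim:isotopy}]
Fix $c\in[0,1]$. For small $\varepsilon>0$, the nearest point retraction $\pi$ onto $L_c$ is smooth and semialgebraic on the $2\varepsilon$-neighbourhood of $L_c$. For $s$ near $c$, the mapping $\pi\colon L_s\to L_c$ is a diffeomorphism, and its inverse $j_s(p)$ is smooth and semialgebraic in $(p,s)$. Define
$$
\beta(v)=\max\big\{0,\,1-{\rm dist}(v,L_c)^2/\varepsilon^2\big\}^3,\qquad
F_s(v)=v+\beta(v)\big(j_s(\pi(v))-\pi(v)\big),
$$
with $F_s(v)=v$ wherever $\beta(v)=0$, and let $\varphi_s=F_s/\|F_s\|$. For $s$ near $c$, this is a semialgebraic family of class $C^2$ of self-mappings of $\Sp^{N-1}$, with $\varphi_c={\rm id}$ and $\varphi_s(L_c)=L_s$. So there is a compact interval $I_c$, which is a neighbourhood of $c$ in $[0,1]$, such that $(v,s)\mapsto(\varphi_s(v),s)$ is a $C^2$ diffeomorphism of $\Sp^{N-1}\times I_c$. In particular, it is bi-Lipschitz.

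Choose $1=s_0>s_1>\dots>s_m=0$ such that each $[s_{i+1},s_i]$ lies in some $I_c$. Starting from $\psi_1={\rm id}$, and using on each of these intervals the corresponding family $\varphi$, we define
$$
\psi_s=\varphi_s\circ\varphi_{s_i}^{-1}\circ\psi_{s_i},\qquad s\in[s_{i+1},s_i].
$$
This family has the required properties.
\end{proof}

For $t\geq0$, we put $h_t(0)=0$ and
$$
h_t(x)=\|x\|\,\psi_s\Big(\frac{x}{\|x\|}\Big),\qquad s=\frac{\|x\|}{\|x\|+t},\qquad x\neq0 .
$$
For $t\leq0$, we put $h_t(x)=-h_{-t}(-x)$. Both formulas give $h_0={\rm id}$. The mapping $h$ is semialgebraic and $\|h_t(x)\|=\|x\|$. Its inverse is given by the same formulas with $\psi_s^{-1}$ in place of $\psi_s$. Since $s/(1-s)=\|x\|/t$, it follows from (\ref{eq:fibres}) that $h_t(X_0)=X_t$ for $t\geq0$. The same holds for $t\leq0$, because $X_{-t}=-X_t$.

It remains to check that $h$ is Lipschitz. Let $t,t'\geq0$, and let $x=\varrho v$ and $x'=\varrho'v'$, where $v,v'$ are unit vectors and $\varrho\geq\varrho'>0$. Denote by $s,s'$ the corresponding parameters. We have $\varrho-\varrho'\leq\|x-x'\|$ and $\varrho'\|v-v'\|\leq2\|x-x'\|$. Moreover,
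$$
\varrho'|s-s'|=\frac{\varrho'}{\varrho+t}\cdot\frac{|(\varrho-\varrho')t'+\varrho'(t'-t)|}{\varrho'+t'}\leq\|x-x'\|+|t-t'| .
$$
If $\Lambda$ is a Lipschitz constant of $(v,s)\mapsto\psi_s(v)$, we obtain
\begin{align*}
\|h_t(x)-h_{t'}(x')\|&\leq(\varrho-\varrho')+\Lambda\varrho'\big(\|v-v'\|+|s-s'|\big)\\
&\leq(1+3\Lambda)\|x-x'\|+\Lambda|t-t'| .
\end{align*}
The last bound is obvious if $x'=0$. So $h$ is Lipschitz on the half-space $t\geq0$, by symmetry on the half-space $t\leq0$, and hence on $\R^N\times\R$. The same estimate applies to $h^{-1}$, and (i) is proved.
\end{proof}

\subsection{Families in which the parity of the multiplicity changes}

\begin{theorem}\label{thm:counterexample}
Let $d\geq3$ and $\epsilon\in\{0,1\}$. There is a real algebraic family $X\subset\R^N\times\R$, with an ambient semialgebraic bi-Lipschitz trivialization, such that each $(X_t,0)$ is an irreducible real analytic germ of dimension $d$ with an isolated singularity, and
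$$
m(X_0,0)\equiv\epsilon,\qquad m(X_t,0)\equiv\epsilon+1\pmod 2\quad\text{for all }t\neq0 .
$$
\end{theorem}

\begin{proof}
By Proposition \ref{prop:two_involutions}, there is a closed connected manifold $L$ of dimension $d-1$ with free involutions $\iota_0$ and $\iota_1$ of degrees $\epsilon$ and $\epsilon+1$. Let $X$ be the family given by Theorem \ref{thm:realization}. The congruences follow from (\ref{eq:multiplicity}) and from parts (ii) and (iii) of that theorem.

By parts (i) and (ii), the intersection of $X_t\setminus\{0\}$ with any open ball centred at the origin is an analytic manifold homeomorphic to $L\times\R$. It is connected, so the germ $(X_t,0)$ is irreducible. Finally, the origin is a singular point, because $C_{X_t}$ is diffeomorphic to the manifold $L$, which is non-orientable and hence is not a sphere.
\end{proof}

Theorems \ref{thm:surfaces} and \ref{thm:counterexample} together answer Problem \ref{prob:real}.

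\begin{corollary}\label{cor:answer}
For an integer $d\geq0$, the following statements are equivalent:
\begin{enumerate}
\item[(a)] $d\leq2$;
\item[(b)] the multiplicity mod $2$ is a bi-Lipschitz invariant of real analytic germs of dimension $d$;
\item[(c)] the multiplicity mod $2$ is constant in every bi-Lipschitz trivial family of real analytic germs of dimension $d$.
\end{enumerate}
\end{corollary}

\begin{remark}
{\rm By \cite[Theorem 4.2]{FernandesJS}, subanalytic arc-analytic bi-Lipschitz homeomorphisms of real analytic germs preserve the multiplicity mod $2$. In the families of Theorem \ref{thm:counterexample} there is therefore no such homeomorphism between $(X_0,0)$ and $(X_t,0)$ for $t\neq0$. Thus arc-analyticity cannot be dropped from that theorem, even for the members $h_t$ of an ambient semialgebraic bi-Lipschitz isotopy which preserves the distance to the origin.}
\end{remark}

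Theorem \ref{thm:realization} also shows that bi-Lipschitz triviality does not control the topology of the projectivized tangent cone.

\begin{example}
{\rm Let $L=\Sp^1\times\Sp^1\subset\C^2$, $\iota_0(z_1,z_2)=(-z_1,z_2)$ and $\iota_1(z_1,z_2)=(-z_1,\bar z_2)$. We obtain a bi-Lipschitz trivial algebraic family of three-dimensional isolated singularities in which $C_{X_t}/a$ is a torus for $t=0$ and a Klein bottle for $t\neq0$.}
\end{example}

\end{document}
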